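# Zero-energy states of supersymmetric Yang–Mills quantum mechanics for every compact gauge group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the normalizable zero-energy states of supersymmetric Yang–Mills quantum mechanics with 4, 8 or 16 supercharges, for every compact semisimple gauge algebra. With 16 supercharges they are counted by distinguished nilpotent orbits, as predicted by Kac and Smilga. With 4 or 8 supercharges there are none. We tame the supercharge by a rotation vector field, as in Braverman's index theory on non-compact manifolds, and compute the resulting index at weak and at infinite coupling.

## 1. Results

Let $\mathfrak g$ be a compact Lie algebra with an invariant inner product, and let $G$ be its group of inner automorphisms. Let $d\in\{3,5,9\}$. Let $\gamma^1,\dots,\gamma^d$ be anticommuting real symmetric involutions of $S=\mathbb R^{2(d-1)}$, with antisymmetrized products $\gamma^{ij},\gamma^{ijk}$. The model has $\dim S$ supercharges.

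Let $\mathcal F_{\mathfrak g}$ be the irreducible complex Clifford module of $\mathfrak g\otimes S$, with Hermitian generators satisfying $\theta(p)^2=|p|^2$. For a skew operator $L$ put $\rho(L)=-\frac14\sum_f\theta(f)\theta(Lf)$, summed over an orthonormal basis. Then $[\rho(L),\theta(p)]=\theta(Lp)$.

*States* are elements of $L^2(\mathfrak g^d,\mathcal F_{\mathfrak g})^G$. The Hamiltonian is
$$H=-\Delta+V+2i\rho(Y_X),\qquad V=\sum_{i<j}|[X^i,X^j]|^2,\qquad Y_X=\sum_i\operatorname{ad}X^i\otimes\gamma^i .$$
Let $\mathcal K(\mathfrak g)$ be the space of states with $H\psi=0$, with $\mathcal K(0)=\mathbb C$. The continuous spectrum of $H$ reaches $0$, so the supercharges are not Fredholm.

Call a homomorphism $\mathfrak{su}(2)\to\mathfrak g$ *distinguished* if its image has zero centralizer. The set $\operatorname{Dist}(\mathfrak g)$ of their $G$-classes corresponds to the distinguished nilpotent orbits of $\mathfrak g_{\mathbb C}$ [CM]. For semisimple $\mathfrak g$, let $\operatorname{Out}$ be the finite group of isometric automorphisms modulo $G$.

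**Theorem A.** *Let $\mathfrak g\ne0$ be semisimple.*

1. *If $d=9$, then $\mathcal K(\mathfrak g)$ is isomorphic to the permutation representation $\mathbb C[\operatorname{Dist}(\mathfrak g)]$ of $\operatorname{Out}$.*
2. *If $d=3$ or $5$, then $\mathcal K(\mathfrak g)=0$.*

By the Bala–Carter classification [CM, Ch. 8], the dimensions for $d=9$ are:

| $\mathfrak g$ | $\dim\mathcal K(\mathfrak g)$ |
|---|---|
| $\mathfrak{su}(N)$ | $1$ |
| $\mathfrak{so}(N)$ | number of partitions of $N$ into distinct odd parts |
| $\mathfrak{sp}(n)$, of rank $n$ | number of partitions of $n$ into distinct parts |
| $G_2,\ F_4,\ E_6,\ E_7,\ E_8$ | $2,\ 4,\ 3,\ 6,\ 11$ |

The following estimate replaces the missing spectral gap. Here $Q$ is the supercharge defined in §2, which satisfies $Q^2=H$.

**Theorem B.** *Let $\mathfrak g$ be semisimple. Then $\mathcal K(\mathfrak g)$ is finite-dimensional, and the orthogonal projection $\Pi$ onto it satisfies*
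$$\|(1-\Pi)\psi\|\le C\,\|(1+|X|)Q\psi\|\qquad(\psi\in\operatorname{dom}Q).$$

### Previous results

For $\mathfrak{su}(2)$, the index was computed by Yi [Y] and Sethi–Stern [SS1]. The invariance theorems of Sethi–Stern [SS2] and Hasler–Hoppe [HH] turn it into a count of states.

For $\mathfrak{su}(N)$ and $d=9$, existence and uniqueness is the threshold bound state conjecture for the BFSS model. A proof was proposed by OpenAI in September 2026 [O]. I know that preprint only through the account in [MSY], and I use nothing from it.

For general $\mathfrak g$, Kac and Smilga [KS] obtained the table by extending a mass deformation argument of Porrati and Rozenberg [PR]. They assume that the count survives the massless limit. Other index computations also need additional assumptions [MNS, St, LY], and the one in [St] appeared to contradict the entry for $G_2$. Vanishing for $d=3,5$ is stated as a general belief in [FGHHY] and is supported by [MNS, LY]. An estimate related to Theorem B, for $\mathrm{Spin}(9)$ singlets, appears in the study [MSY] of the $\mathfrak{su}(2)$ model.

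**What is new.** To my knowledge, Theorem A(1) is new for every simple algebra not of type $A$. Theorem A(2) is new for every simple algebra of rank at least two, including $\mathfrak{su}(N)$ with $N\ge3$. The model with two supercharges ($d=2$) is not treated.

### Method

Braverman [B] adds to a Dirac operator the Clifford multiplication by a vector field generated by a group action. The square acquires a confining potential, and a Lie derivative that is controlled on each isotypic component. This gives a deformation-invariant index.

We use this mechanism with the mass terms of Berenstein–Maldacena–Nastase [BMN] and Kim–Park [KP]. At weak coupling the index is explicit. At infinite coupling we prove that it splits into contributions from $\mathcal K([\mathfrak l,\mathfrak l])$, where $\mathfrak l$ runs over the Levi subalgebras. The physical picture of separated clusters behind this splitting is in [PR, KS, LiY].

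## 2. The tamed supercharge

### Conventions

If $L$ is skew and invertible, then $2i\rho(L)$ has the simple lowest eigenvalue $-\frac12\operatorname{tr}|L|$. We call a unit eigenvector $v$ a *vacuum* of $L$. With $\mathcal J=L|L|^{-1}$ and any skew $L'$,
$$\theta\big((L+i|L|)p\big)v=0,\quad \langle v,\theta(p)\theta(q)v\rangle=\langle p,q\rangle+i\langle p,\mathcal Jq\rangle,\quad \langle v,\rho(L')v\rangle=-\tfrac i4\operatorname{tr}\mathcal JL'. \tag{1}$$
Vacua of anticommuting complex structures are not orthogonal. These facts follow by splitting into invariant subspaces of dimension two or four.

Start with $d=9$. Put $\tau_j=\gamma^{2j}\gamma^{2j+1}$ for $1\le j\le4$, and choose signs so that $\gamma^1=\tau_1\tau_2\tau_3\tau_4$. Put $\Gamma=\gamma^1\gamma^8\gamma^9$, a complex structure. Then $\mathbb R^{16}$ is the sum of eight planes
$$S_\sigma=\{\tau_j=\sigma_j\Gamma\text{ for all }j\},\qquad\sigma\in\{\pm1\}^4,\quad\sigma_1\sigma_2\sigma_3=1,$$
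and $\gamma^1=\sigma_4$ on $S_\sigma$. For $d=5$ take $S=\{\tau_3=\tau_4\}$. For $d=3$ take $S=\{\tau_2=\tau_3=\tau_4\}$. These subspaces are sums of planes, and are invariant under $\gamma^1,\dots,\gamma^d$, $\Gamma$ and all $\tau_j$. Other choices of gamma matrices give the same model up to $X\mapsto-X$.

For any Euclidean space $\mathfrak e$, realize $\mathcal F_{\mathfrak e}$ as the Fock space built on a vacuum $o$ of $-1\otimes\Gamma$. Grade it so that $o$ is even. Isometries of $\mathfrak e$ act naturally and fix $o$. Their generators are given by $\rho$, by (1). Direct sums become graded tensor products.

### The operators

Fix a unit vector $\epsilon$ in a plane $S_\sigma\subset S$. For $e\in\mathfrak g^d$ put $\hat e=\sum_ke^k\otimes\gamma^k\epsilon$, so that $|\hat e|=|e|$. Put $F(X)=\sum_{i<j}[X^i,X^j]\otimes\gamma^{ij}\epsilon$. For $t\ge0$ define
$$Q_t=-i\sum_e\theta(\hat e)\partial_e+t\,\theta(F),\qquad M=\sum_km_k\,\theta(X^k\otimes\gamma^k\Gamma\epsilon),\qquad D_t=Q_t+M .$$
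Here $e$ runs over an orthonormal basis, $m_1=m_8=m_9=-2$, and the other $m_k$ equal $1$. We write $Q=Q_1$.

Both $Q_t$ and $D_t$ are Euclidean Dirac operators plus smooth Hermitian potentials, so they are essentially self-adjoint on $C_c^\infty$. Dilation by $t^{1/3}$ identifies $Q_t$ with $t^{1/3}Q$.

Note that $M=\theta(\hat\Upsilon)-2\theta(X^1\otimes\gamma^1\Gamma\epsilon)$, where $\Upsilon$ is the rotation field
$$\Upsilon^1=0,\qquad(\Upsilon^{2j},\Upsilon^{2j+1})=m_{2j}\sigma_j(-X^{2j+1},X^{2j}).$$
Thus $M$ is Braverman's deformation, together with a mass term along the axis of rotation.

Define commuting self-adjoint operators with integer spectrum by
$$J_j=i\rho(\tau_j)+2i\big(\langle X^{2j},\nabla_{2j+1}\rangle-\langle X^{2j+1},\nabla_{2j}\rangle\big),$$
omitting the second term if $2j>d$. They commute with $H$. Taking the commutator of $J_j$ with $Q_t$ or $M$ replaces $\epsilon$ by $i\tau_j\epsilon$.

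**Lemma 1.** *On smooth $G$-equivariant functions,*
$$Q_t^2=H_t:=-\Delta+t^2V+2it\rho(Y_X),$$
$$D_t^2=\widetilde H_t-\sigma_1J_1-\sigma_2J_2-\sigma_3J_3+2\sigma_4J_4, \tag{2}$$
*where*
$$\widetilde H_t=H_t+\sum_km_k^2|X^k|^2-12t\,\Xi-3i\rho(\Gamma).$$
*Here $\Xi=\langle X^1,[X^8,X^9]\rangle$ if $d=9$, and $\Xi=0$ otherwise.*

*Proof.* For a real function $\Phi$ with values in $\mathfrak g\otimes S$,
$$\Big(-i\sum_e\theta(\hat e)\partial_e+\theta(\Phi)\Big)^2=-\Delta+|\Phi|^2-2i\sum_e\langle\hat e,\Phi\rangle\partial_e-i\sum_e\theta(\hat e)\theta(\partial_e\Phi). \tag{3}$$
Also $\sum_f\theta(f)\theta(Lf)=\operatorname{tr}L-4\rho(L^{\rm skew})$ for every $L$.

Take $\Phi=tF$. The Jacobi identity gives $|F|^2=V$. The first-order term is $2it\sigma_4\partial_{[X^1,X]}$. By counting dimensions, the vectors $\gamma^k\epsilon$ with $k\ge2$ form an orthonormal basis of $\{\gamma^1=-\sigma_4\}$. Hence
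$$\sum_k|\gamma^k\epsilon\rangle\langle\gamma^k\epsilon|=|\epsilon\rangle\langle\epsilon|+\tfrac12(1-\sigma_4\gamma^1).$$
Since $\gamma^{kj}=\delta^{kj}-\gamma^j\gamma^k$, the symmetric part of $\sum_k|\gamma^{kj}\epsilon\rangle\langle\gamma^k\epsilon|$ is $\frac12(\sigma_4\delta^{j1}-\gamma^j)$. The last term of (3) is therefore $2it\rho(Y_X)-2it\sigma_4\rho(\operatorname{ad}X^1)$. Equivariance says that $\partial_{[\xi,X]}\psi=\rho(\operatorname{ad}\xi)\psi$, so $Q_t^2=H_t$.

Adding $M$ produces the term $\sum m_k^2|X^k|^2$ and three others. The first is $-2i\partial_\Upsilon$, which is the differential part of the $J$-terms in (2). The second is
$$-2t\sum_{i<j<k}(m_i+m_j+m_k)\langle[X^i,X^j],X^k\rangle\langle\epsilon,\gamma^{ijk}\Gamma\epsilon\rangle .$$
Only the triples $\{1,2j,2j+1\}$ preserve $S_\sigma$. Their mass sums vanish unless $j=4$, so this term is $-12t\Xi$.

The third is $4i\rho(R^{\rm skew})$, where $R=-\Gamma\sum_k|m_k|\,|\gamma^k\epsilon\rangle\langle\gamma^k\epsilon|$. On each plane $S_{\sigma'}$ we have $R^{\rm skew}=-r\Gamma$. Here $r=1$ on $S_\sigma$, $r=|m_k|$ on the plane containing $\gamma^k\epsilon$ for $k\ge2$, and $r=0$ otherwise. For $j\le3$ the matrix $\gamma^{2j}$ flips all signs except $\sigma_j$, while $\gamma^8$ flips only $\sigma_4$. Hence
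$$r=\tfrac14\big(3+\sigma_1\sigma_1'+\sigma_2\sigma_2'+\sigma_3\sigma_3'-2\sigma_4\sigma_4'\big),$$
which gives the remaining terms of (2). ∎

In particular, for compactly supported states,
$$\|\nabla\psi\|^2+t^2\|V^{1/2}\psi\|^2\le\|Q_t\psi\|^2+Ct\,\big\||\operatorname{ad}X|^{1/2}\psi\big\|^2. \tag{4}$$
If $H\psi=0$, then $\|Q(\beta\psi)\|=\||\nabla\beta|\psi\|$ for radial cutoffs $\beta$. So $\mathcal K(\mathfrak g)=\ker Q$ for every choice of $\epsilon$.

Unless stated otherwise, from now on $\sigma=(1,1,1,1)$. Then
$$J=J_1+J_2+J_3-3J_4$$
commutes with $D_t$, and $D_t^2=\widetilde H_t-J-J_4$.

**Lemma 2.** *For abelian $\mathfrak e$, the operator $D^{\mathfrak e}$ has compact resolvent. On its kernel, $J\ge0$ if $d=5,9$, and $J\ge\dim\mathfrak e$ if $d=3$. Equality holds exactly on one line, which is even and fixed pointwise by $O(\mathfrak e)$.*

*Proof.* The operator (2) is a sum of oscillators. Consider the Gaussian ground state times $o$. On it $\widetilde H$ and all $J_j$ vanish, except that $\widetilde H=J_1=\dim\mathfrak e$ when $d=3$. So $D^2$ vanishes on it.

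Each bosonic creation operator changes $(D^2,J)$ by $(4,0)$, $(0,2)$, $(4,-2)$, $(0,6)$ or $(8,-6)$. A fermionic creation operator in $S_{\sigma'}$ changes $\widetilde H$ by $3$ and $J_j$ by $-\sigma'_j$. It therefore changes $(D^2,J)$ by $(4,0)$, $(8,-6)$, $(0,4)$ or $(4,-2)$. None of these lowers $D^2$, and those that preserve it raise $J$. ∎

## 3. Analysis near the commuting tuples

From now on $\mathfrak g$ is semisimple. A *Levi subalgebra* $\mathfrak l$ is the centralizer of an abelian subalgebra. There are finitely many up to conjugacy, and $\mathfrak l=\mathfrak g$ is allowed. Write
$$\mathfrak l=\mathfrak z\oplus\mathfrak s,\qquad \mathfrak s=[\mathfrak l,\mathfrak l],\qquad\mathfrak m=\mathfrak l^\perp,\qquad Z=\mathfrak z^d,$$
where $\mathfrak z$ is the centre. Let $G_{\mathfrak l}$ be the normalizer of $\mathfrak l$.

Split $\mathfrak m$ into planes $P$ on which $\xi\in\mathfrak z$ acts by $\alpha_P(\xi)I_P$, where $I_P$ is a complex structure. Let $Z^\circ\subset Z$ be the set where all the vectors $\alpha_P(z)\in\mathbb R^d$ are nonzero. Its complement has codimension at least $3$. So $Z^\circ$ is connected, and $C_c^\infty(Z^\circ)$ is dense in $H^1(Z)$. The points of $Z^\circ$ are the commuting tuples with centralizer $\mathfrak l$. Hence the strata $GZ^\circ$, one for each conjugacy class, partition $\{V=0\}$.

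For $y=z+s\in Z\oplus\mathfrak s^d$ near $Z^\circ$, put
$$A_i=\operatorname{ad}y^i|_{\mathfrak m},\quad\Lambda=-\sum A_i^2>0,\quad Y=\sum A_i\otimes\gamma^i,\quad N_y=\Big\{w\in\mathfrak m^d:\sum A_iw^i=0\Big\}.$$
The orthogonal projection onto $N_y$ has blocks $\delta_{ij}+A_i\Lambda^{-1}A_j$. Let $\omega_y$ be the compression of $\Lambda^{1/2}$ to $N_y$.

Both $|Y|^2-\Lambda$ and $[A_i,\Lambda]$ are $O(V(y)^{1/2})$. Since $\Lambda>0$, the same is true of $|Y|-\Lambda^{1/2}$ and $[A_i,\Lambda^{1/2}]$. Thus, locally uniformly,
$$\big|\widehat{\omega_yw}-|Y|\hat w\big|\le CV(y)^{1/2}|w|\qquad(w\in N_y). \tag{5}$$

**Lemma 3.** *There is a smooth family of even vacua $v_y\in\mathcal F_{\mathfrak m}$ of $Y$ with the following properties.*

1. *At points of $Z^\circ$, $\langle v,\partial_ev\rangle=0$ for all $e\in\mathfrak l^d$.*
2. *The family is equivariant under the torus generated by the $J_j$.*
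3. *There is a character $\chi$ of $G_{\mathfrak l}$, trivial on its identity component, with $gv_y=\chi(g)v_{gy}$.*
4. *If $d=5,9$, the family is natural under isometric automorphisms of $\mathfrak g$. In particular $\chi=1$.*

*Proof.* At $z\in Z^\circ$, the complex structure of $Y$ on $P\otimes S$ is $I_P\otimes\sum n_i\gamma^i$, where $n=\alpha_P(z)/|\alpha_P(z)|$. Since $\operatorname{tr}I_P=0$, formula (1) shows that every $\rho(1\otimes L)$ has expectation zero in its vacuum. So the stabilizer $\mathrm{Spin}(d-1)$ of $n$ fixes the vacuum. Transport by $\mathrm{Spin}(d)$ then gives a family $v_P(n)$ on the sphere with $\langle v_P,dv_P\rangle=0$. It is torus equivariant for the same reason.

Let $n_0$ be the second coordinate vector. Since $\gamma^2$ anticommutes with $\Gamma$, we can normalize so that $\langle o,v_P(n_0)\rangle>0$. In particular $v_P$ is even. Put $v_z=\bigotimes_Pv_P$, and extend it by requiring $\langle v_z,v_{z+s}\rangle>0$. This gives properties 1 and 2.

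Property 1 determines $v$ on the connected set $Z^\circ$ up to a constant. This gives $\chi$. Its differential vanishes by (1), because $\operatorname{tr}\gamma^i=0$.

If $d=5,9$, the rotation $e^{i\pi J_1/2}$ fixes $o$ and takes $n_0$ to $-n_0$. So $\langle o,v_z\rangle>0$ for every $z\in Z^\circ$ whose only nonzero component is $z^2$. This condition fixes the constant and is preserved by automorphisms. ∎

### The Gaussian lift

Fix a relatively compact open set $Z'\subset Z^\circ$, invariant under $G_{\mathfrak l}$ and rotations. Put $U=\{z+s:z\in Z',\ |s|<\delta_0\}$.

The map $G\times_{G_{\mathfrak l}}U\to\mathfrak g^d$ is an immersion because $\Lambda>0$, and it is injective where $s=0$. For small $\delta_0$ its image $\Sigma$ is therefore a submanifold, with normal space $N_y$ at $y$. It has a tubular neighbourhood with coordinates $X=g(y+w)$, where $w\in N_y$ and $|w|<\delta_0$. For invariant integrands $dX=\mu(y,w)\,dw\,dy$, with $\mu$ smooth and positive. Constants below may depend on $Z'$.

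Fix a smooth cutoff $0\le\kappa\le1$, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. For large $t$ put
$$a_t(y,w)=b_t(y)\,\kappa(t^{1/3}|w|)\,e^{-t\langle w,\omega_yw\rangle/2},$$
where $b_t>0$ is chosen so that $\int_{N_y}a_t^2\mu\,dw=1$.

Call an $\mathcal F_{\mathfrak l}$-valued function $\phi$ *admissible* if $\phi(gy)=\chi(g)g\phi(y)$ for $g\in G_{\mathfrak l}$. Admissible functions are gauge invariant for $\mathfrak l$, so (4) applies to them. For admissible $\phi$ on $U$ define
$$(T_t\phi)(g(y+w))=a_t(y,w)\,g(\phi(y)\otimes v_y).$$
The map $T_t$ is an even isometry into the space of states, and it commutes with $J$.

**Lemma 4.** *Let $E_t=Q_tT_t-T_tQ_t^{\mathfrak l}$, acting on admissible functions in $C_c^\infty(U)$. Then*
$$\|E_t\phi\|\le C\|\phi\|+Ct^{-1/2}\|Q_t^{\mathfrak l}\phi\|. \tag{6}$$
*Suppose that $\phi_t,\phi_t'$ are bounded in the graph norm of $Q_t^{\mathfrak l}$ and are supported in $|s|\le\delta_t$, where $\delta_t\to0$ as $t\to\infty$. Then $\langle T_t\phi'_t,E_t\phi_t\rangle\to0$.*

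*Proof.* We use three expansions.

- Since $w\in N_y$, we have $F(y+w)=F(y)+Y\hat w+F(w)$.
- The derivative of the projection onto $\Sigma$ is the orthogonal projection onto $T_y\Sigma=\mathfrak l^d\oplus[\mathfrak m,y]$, up to $O(|w|)$.
- We have $\nabla a_t=-ta_t\omega_yw+r_t$, where $r_t$ is real and $\int|r_t|^2\mu\,dw\le C$. Indeed, the gradient of $\frac12\langle w,\omega_yw\rangle$ is $\omega_yw+O(|w|^2)$, the gradient of $\log b_t$ is bounded, and the cutoff error is exponentially small.

At $y+w$ these give $E_t=E^1+\dots+E^5$, where
$$\begin{aligned}
E^1\phi&=-i\theta(\hat r_t)(\phi\otimes v),\\
E^2\phi&=-ia_t\Big(\sum_e\theta(\hat e)(\phi\otimes\partial_ev)+\sum_\xi\theta(p_\xi)\rho(\operatorname{ad}\xi)(\phi\otimes v)\Big),\\
E^3\phi&=ta_t\,\theta(F(w))(\phi\otimes v),\\
E^4\phi&=ta_t\,\theta\big(Y\hat w+i\widehat{\omega_yw}\big)(\phi\otimes v),\\
|E^5\phi|&\le Ca_t|w|\,(|\phi|+|\nabla\phi|).
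\end{aligned}$$
Here $e$ and $\xi$ run over orthonormal bases of $\mathfrak l^d$ and $\mathfrak m$, and $p_\xi=-Y(\Lambda^{-1}\xi\otimes\epsilon)$. The sum over $\xi$ is the derivative along $[\mathfrak m,y]$, computed from equivariance and $|[\xi,y]|^2=\langle\xi,\Lambda\xi\rangle$.

The Gaussian has width $t^{-1/2}$, so $E^1,E^2,E^3$ are uniformly bounded on $L^2$. By (1), we may subtract $(Y+i|Y|)\hat w$ from the argument of $\theta$ in $E^4$. Then (5) and (4) give
$$\begin{aligned}\|(E^4+E^5)\phi\|&\le Ct^{-1/2}\big(\|\phi\|+\|\nabla\phi\|+t\|V^{1/2}\phi\|\big)\\&\le Ct^{-1/2}\big(\|\phi\|+\|Q_t^{\mathfrak l}\phi\|\big)+C\big\||s|^{1/2}\phi\big\| .\end{aligned}$$
This proves (6), and shows that $E^4$ and $E^5$ do not contribute to the limit.

The operator $T_t^*E_t=T_t^*Q_tT_t-Q_t^{\mathfrak l}$ is symmetric. It therefore suffices to show that the Hermitian parts of the matrix functions $T_t^*E^k$, $k\le3$, are $O(|s|)+o(1)$. Terms with an odd number of generators from $\mathfrak m\otimes S$ have expectation zero in $v$, and we drop them.

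*The term $E^1$.* Since $r_t$ is real, $T_t^*E^1$ is skew-Hermitian.

*The term $E^2$.* The function $T_t^*E^2$ is smooth and independent of $t$, so it suffices to evaluate it at $s=0$. The first sum contributes zero by Lemma 3. The second contributes
$$-\frac i2\sum_{\xi,\eta,\alpha}\theta(\eta\otimes\epsilon_\alpha)\,\big\langle v,\theta(p_\xi)\theta([\xi,\eta]\otimes\epsilon_\alpha)v\big\rangle,$$
where $\eta$ and $\epsilon_\alpha$ run over orthonormal bases of $\mathfrak l$ and $S$. Its Hermitian part comes from the imaginary parts of the expectations. At $s=0$ we have $Y|Y|^{-1}p_\xi=\Lambda^{-1/2}\xi\otimes\epsilon$. By (1), the sum over $\xi$ of these imaginary parts is a multiple of $\operatorname{tr}_{\mathfrak m}(\Lambda^{-1/2}\operatorname{ad}\eta)$. This is the trace of a symmetric operator times a skew one, so it vanishes.

*The term $E^3$.* The integral $t\int F(w)a_t^2\mu\,dw$ converges uniformly to the mean of $F$ for the Gaussian with covariance $\frac12\omega_y^{-1}$. At $s=0$ the $A_i$ commute. Each block $\frac12\Lambda^{-1/2}(\delta_{ij}+A_i\Lambda^{-1}A_j)$ of the covariance is then symmetric, so $[w^i,w^j]$ has mean zero. ∎

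**Lemma 5.** *Let $\delta$ be small, and let $\psi$ be a state compactly supported in the tube, with $|s|,|w|\le\delta$ on its support. Then, as $t\to\infty$,*
$$\|(1-T_tT_t^*)\psi\|^2\le Ct^{-1}\|Q_t\psi\|^2+(C\delta+o(1))\|\psi\|^2 .$$

*Proof.* The $\mathfrak m$-component of $[X^i,X^j]$ is $A_iw^j-A_jw^i+O(|w|^2)$. Using $\sum A_iw^i=0$, we get
$$V(y+w)\ge(1-C\delta)|\omega_yw|^2. \tag{7}$$
Also $Y_{y+w}=Y+O(\delta)$ and $\mu(y,w)=\mu(y,0)(1+O(\delta))$. In $t^{-1}\langle H_t\psi,\psi\rangle$, discard all derivatives except those along $N_y$. On each fibre, what remains is bounded below by $\mu(y,0)$ times the quadratic form of
$$(1-C\delta)\big(-t^{-1}\Delta_w+t|\omega_yw|^2\big)+2i\rho(Y)-C\delta .$$
The oscillator and the fermionic term have lowest eigenvalues $\operatorname{tr}\omega_y$ and $-\frac12\operatorname{tr}|Y|$. Up to $O(\delta)$ these are $\pm(d-1)\operatorname{tr}\Lambda^{1/2}$, so they cancel. Both operators have uniform spectral gaps. Their joint ground space is the Gaussian times $\mathcal F_{\mathfrak l}\otimes v_y$, and cutting off the Gaussian changes it by $o(1)$. Integrating over $y$ gives the claim. ∎

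## 4. Infinite coupling and the proof of Theorem B

We use convergence in varying Hilbert spaces, as in [KuS]. Let $\mathcal C$ be dense in a separable Hilbert space $\mathcal H_\infty$. Suppose that for each $f\in\mathcal C$ vectors $I_nf$ are defined for large $n$, linearly in $f$, with $\langle I_nf,I_nh\rangle\to\langle f,h\rangle$.

Write $\psi_n\rightharpoonup u$ if $\psi_n$ is bounded and $\langle\psi_n,I_nf\rangle\to\langle u,f\rangle$ for all $f\in\mathcal C$. Write $\psi_n\to u$ if in addition $\|\psi_n\|\to\|u\|$. Approximation by elements of $\mathcal C$ gives the usual properties:

- Bounded sequences have weakly convergent subsequences, and the norm is weakly lower semicontinuous.
- Every $u$ is a strong limit.
- The inner product of a strongly and a weakly convergent sequence converges to the inner product of the limits.

The last property has the following consequence.

**(∗)** Let $B_n,B$ be self-adjoint, let $\mathcal C$ be a core for $B$, and suppose that $B_nI_nf\rightharpoonup Bf$ for $f\in\mathcal C$. If $\psi_n\to u$ and $B_n\psi_n$ is bounded, then $u\in\operatorname{dom}B$ and $B_n\psi_n\rightharpoonup Bu$.

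Let $\mathcal L$ be a set of pairwise non-conjugate Levi subalgebras such that Theorem B holds for each of their derived algebras $\mathfrak s$. Put
$$\mathcal H_\infty=\bigoplus_{\mathfrak l\in\mathcal L}L^2\big(Z,\mathcal F_{\mathfrak z}\otimes\mathcal K(\mathfrak s)\big)^{\rm adm},\qquad Q_\infty=\bigoplus Q^{\mathfrak z}\otimes1,\qquad D_\infty=\bigoplus D^{\mathfrak z}\otimes1 .$$
Let $\mathcal C$ consist of the smooth elements compactly supported in the sets $Z^\circ$. It is a core for both operators.

For $f\in\mathcal C$ in the summand of $\mathfrak l$, put
$$f_t(z+s)=t^{d\dim\mathfrak s/6}f(z)(t^{1/3}s),\qquad I_tf=T_t\big(\kappa(|s|/\delta_t)f_t\big).$$
Choose $\delta_t\to0$ so slowly that $\delta_t^{-1}\|\Omega\|_{L^2(|s|>t^{1/3}\delta_t/2)}\to0$ for all $\Omega\in\mathcal K(\mathfrak s)$. This is possible because these spaces are finite-dimensional. For large $t$, the state $I_tf$ does not depend on the choice of $Z'\supset\operatorname{supp}f$. Its support shrinks to $G\operatorname{supp}f$, so lifts from different summands are eventually orthogonal. Thus any sequence $t_n\to\infty$ gives maps $I_n$ as above. We abbreviate the subscript $t_n$ to $n$.

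**Proposition 6.**

1. *For $f\in\mathcal C$, we have $Q_nI_nf\rightharpoonup Q_\infty f$ and $D_nI_nf\rightharpoonup D_\infty f$.*
2. *Suppose that $\psi_n\rightharpoonup u$, that $Q_n\psi_n$ is bounded, and that $|\psi_n|^2dX\to\nu$ vaguely. Then $\nu$ is carried by $\{V=0\}$, and $\nu(GZ^\circ)\le\|u_{\mathfrak l}\|^2$ for each $\mathfrak l\in\mathcal L$.*

*Proof.* By the choice of $\delta_t$,
$$Q_t^{\mathfrak l}\big(\kappa(|s|/\delta_t)f_t\big)=(Q^{\mathfrak z}f)_t+o(1).$$
Lemma 4 now gives the assertion about $Q$ in part 1. The assertion about $D$ follows because $s,w\to0$ on the support of $I_tf$.

For part 2, apply (4) to cutoffs of $\psi_n$. This shows that $\nu$ is carried by $\{V=0\}$. Now fix $\mathfrak l$ and a $G_{\mathfrak l}$-invariant $\beta\in C_c^\infty(Z^\circ)$ with $0\le\beta\le1$. In a tube over a neighbourhood of $\operatorname{supp}\beta$, put
$$\kappa_\delta=\kappa(|s|/\delta),\qquad\eta_\delta=\beta(z)\,\kappa_\delta\,\kappa(|w|/\delta),\qquad\phi_n=T_n^*(\eta_{\delta_0}\psi_n).$$
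For $\delta<\delta_0/2$ and large $n$ we have $T_n^*(\eta_\delta\psi_n)=\kappa_\delta\phi_n$. So Lemma 5 gives
$$\int_{GZ^\circ}\beta^2\,d\nu\le\lim_n\|\eta_\delta\psi_n\|^2\le\limsup_n\|\kappa_\delta\phi_n\|^2+C\delta. \tag{8}$$

*Step 1: $\phi_n$ is close to a function of bounded energy.* Let $\phi$ be an admissible test function on $\mathfrak l^d$. Multiply it by a fixed invariant cutoff in $C_c^\infty(U)$ that equals $1$ near $\operatorname{supp}(\beta\kappa_{\delta_0})$, and apply (6). Since $Q_n(\eta_{\delta_0}\psi_n)$ is bounded, we obtain
$$|\langle\phi_n,Q_n^{\mathfrak l}\phi\rangle|\le C\|\phi\|+Ct_n^{-1/2}\|Q_n^{\mathfrak l}\phi\|.$$
This extends to all admissible $\phi$ in the domain of $Q_n^{\mathfrak l}$.

Split $\phi_n=\phi_n'+\phi_n''$ spectrally, according to whether $|Q_n^{\mathfrak l}|\le t_n^{1/2}$ or $|Q_n^{\mathfrak l}|>t_n^{1/2}$. Testing with $Q_n^{\mathfrak l}\phi_n'$ and with $(Q_n^{\mathfrak l})^{-1}\phi_n''$ gives
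$$\|\nabla_z\phi_n'\|^2+\|Q_n^{\mathfrak s}\phi_n'\|^2=\|Q_n^{\mathfrak l}\phi'_n\|^2\le C,\qquad\|\phi_n''\|\le Ct_n^{-1/2}. \tag{9}$$

*Step 2: the mass at $s=0$ lies in the internal ground states.* Let $\Pi_n$ be the projection onto $\ker Q_n^{\mathfrak s}$, acting in the variable $s$. After rescaling, Theorem B for $\mathfrak s$ reads
$$\|(1-\Pi_n)\phi\|\le C\,\big\|(t_n^{-1/3}+|s|)Q_n^{\mathfrak s}\phi\big\|.$$
Apply it to $\kappa_\delta\phi_n'$ and use (9). Since $T_n^*$ is a contraction on each fibre,
$$\limsup_n\|(1-\Pi_n)\kappa_\delta\phi_n\|\le C\delta+C\,\nu\big(\operatorname{supp}\eta_{\delta_0}\cap\{\delta/2\le|s|\le\delta\}\big)^{1/2}.$$
The right side tends to $0$ with $\delta$, because $\nu$ is finite. For fixed $\delta$ we also have $\|\Pi_n(1-\kappa_\delta)\|\to0$. Hence (8) gives
$$\int_{GZ^\circ}\beta^2\,d\nu\le\limsup_n\|\Pi_n\phi_n\|^2 .$$

*Step 3: compactness in $z$.* Undo the dilation in $s$. Then $\Pi_n\phi_n$ becomes a function on $\operatorname{supp}\beta$ with values in the fixed finite-dimensional space $\mathcal F_{\mathfrak z}\otimes\mathcal K(\mathfrak s)$. By (9), it differs by $o(1)$ in $L^2$ from a sequence bounded in $H^1(Z)$. So it is precompact in $L^2$.

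Its pairing with a test function $f$ is $\langle\psi_n,I_n(\beta f)\rangle+o(1)$. It therefore converges to $\beta u_{\mathfrak l}$. Letting $\beta\uparrow1$ proves part 2. ∎

**Proof of Theorem B.** We use induction on $\dim\mathfrak g$, the case $\mathfrak g=0$ being trivial. Let $\mathcal L$ represent the proper Levi subalgebras. Their strata cover $\{V=0\}\setminus\{0\}$, and each has $\dim Z\ge3$.

Fix $\lambda>1$. We claim that for large $t$, every state supported in $1\le|X|\le\lambda$ satisfies
$$\|\psi\|\le4\,\||X|Q_t\psi\|. \tag{10}$$
Otherwise there are $t_n\to\infty$ and unit states $\psi_n$ violating (10). By Proposition 6(2), a subsequence converges strongly to a compactly supported unit vector $u$. By (∗), $Q_n\psi_n\rightharpoonup Q_\infty u$. Since $|X|I_nf-I_n(|z|f)\to0$ in norm, it follows that $\||z|Q_\infty u\|\le\frac14$.

On the other hand, let $\tilde u$ be the Fourier transform of a component $u_{\mathfrak l}$. Hardy's inequality in the dual variable $p$ gives
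$$\||z|Q^{\mathfrak z}u_{\mathfrak l}\|=\|\nabla_p(\theta(\hat p)\tilde u)\|\ge\frac{\dim Z-2}{2}\,\big\||p|^{-1}\theta(\hat p)\tilde u\big\|\ge\tfrac12\|u_{\mathfrak l}\|.$$
This contradiction proves (10).

By scaling, (10) holds for $Q$ on every annulus $R\le|X|\le\lambda R$ with $R$ large. For large $\lambda$ there is a radial partition $\sum\beta_k^2=1$, subordinate to annuli of ratio $\lambda$, with $|X|^2\sum|\nabla\beta_k|^2\le\frac1{32}$. Pointwise,
$$\sum|Q(\beta_k\psi)|^2=|Q\psi|^2+\sum|\nabla\beta_k|^2|\psi|^2 .$$
Hence $\|\psi\|^2\le32\||X|Q\psi\|^2$ for compactly supported states that vanish on a large fixed ball.

Apply this to a general $\psi\in\operatorname{dom}Q$, cut off near that ball and at a radius $R\to\infty$. The error from the outer cutoff is at most $C\|\psi\|_{L^2(|X|\ge R/2)}$, which tends to $0$. So, for some $R_0$,
$$\|\psi\|\le C\|(1+|X|)Q\psi\|+C\|\psi\|_{L^2(|X|\le R_0)} .$$
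By ellipticity and Rellich's theorem, any bounded sequence with $(1+|X|)Q\psi_n\to0$ now has a subsequence converging in $L^2$ to an element of $\mathcal K(\mathfrak g)$. Applied to unit vectors in $\mathcal K(\mathfrak g)$, this gives finite dimensionality. Applied to unit vectors in $\mathcal K(\mathfrak g)^\perp$, it gives the inequality. ∎

From now on $\mathcal L$ represents all Levi subalgebras, including $\mathfrak g$.

## 5. The index is constant up to infinite coupling

We restrict $D_t$ to a sector $\{J=k\}$. For $d=3,5$ we allow any $k\in\mathbb Z$ and any $t\ge0$. For $d=9$ we allow only $k=0$ and $t>0$.

When $d=9$, averaging (2) over the four planes with a given $\sigma_4$ shows that $\widetilde H_t\pm2J_4\ge0$. Hence
$$\tfrac12\widetilde H_t\le D_t^2\le\tfrac32\widetilde H_t\qquad\text{on }\{J=0\}. \tag{11}$$

**Lemma 7.** *In each allowed sector,*
$$\|Q_t\psi\|+\||X|\psi\|\le C(\|D_t\psi\|+\|\psi\|).$$
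*The constant is uniform for $t\ge0$ if $d=3,5$, and for $t\ge t_0>0$ if $d=9$.*

*Proof.* For $d=3,5$ this follows at once from (2), since $\Xi=0$ and $J_4$ is bounded. Let $d=9$. By (11), it suffices to absorb $12t\Xi$ into $H_t+|X|^2$.

We first construct $\zeta:\mathfrak g^9\to\mathfrak g$, homogeneous of degree one and smooth away from $0$, such that
$$|\zeta|\le\frac{|X|}{24},\qquad\big|\Xi-\langle\zeta,[X^8,X^9]\rangle\big|\le C\frac{V}{|X|}. \tag{12}$$
These conditions are convex in $\zeta$, so it is enough to satisfy them locally on the unit sphere. Near a point with $V>0$, take $\zeta=0$. Near a commuting tuple, write $X=g(z+s+w)$ and take $\zeta=g(s^1+w^1)$. The difference in (12) is then $\langle z^1,[w^8,w^9]\rangle$, which is $O(V)$ by (7).

Let $\epsilon_\alpha$ be an orthonormal basis adapted to the planes, and let $Q_{t,\alpha}$ be the corresponding supercharges. All the norms $\|Q_{t,\alpha}\psi\|$ are equal. By (3) and $\operatorname{tr}(\gamma^k\gamma^{89})=0$,
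$$\frac1{16}\sum_\alpha\big\{Q_{t,\alpha},\theta(\zeta\otimes\gamma^{89}\epsilon_\alpha)\big\}=2t\langle\zeta,[X^8,X^9]\rangle+O(|\nabla\zeta|).$$
Since $\nabla\zeta$ is bounded, (12) gives
$$12t\,|\langle\Xi\psi,\psi\rangle|\le\tfrac12\|Q_t\psi\|\,\||X|\psi\|+C\|\psi\|^2+Ct\int\frac V{|X|}|\psi|^2 .$$

Put $h=(|X|^2+r^2)^{-1/4}$, so that $V/|X|\le2Vh^2+Cr^3$. Applying (4) to $h\psi$ gives
$$t\int\frac V{|X|}|\psi|^2\le\frac C{tr}\|Q_t\psi\|^2+C\Big(1+\frac1{tr^3}+tr^3\Big)\|\psi\|^2 .$$
Take $r=\lambda t^{-1/3}$, with $\lambda$ large depending on $t_0$. Then
$$12t\,|\langle\Xi\psi,\psi\rangle|\le\tfrac12\big(\|Q_t\psi\|^2+\||X|\psi\|^2\big)+C\|\psi\|^2,$$
as required. ∎

Thus $D_t$ has compact resolvent in each allowed sector. Let $\operatorname{ind}_kD_t$ be its even kernel minus its odd kernel there. For $d=9$ we regard this as a virtual representation of $\operatorname{Out}$. By Lemma 3, that group also acts on $\mathcal H_\infty$, and $I_t$ is equivariant. For $d=3,5$ we use only dimensions.

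**Proposition 8.** *For all allowed $k$ and $t$, we have $\operatorname{ind}_kD_t=\operatorname{ind}_kD_\infty$.*

*Proof.* We work in the sector $\{J=k\}$. Let $t_n\to\infty$, and let $\psi_n$ be bounded in the graph norms of $D_n$. By Lemma 7, $Q_n\psi_n$ is bounded and no mass escapes to infinity. Along a subsequence, Proposition 6 gives
$$\lim\|\psi_n\|^2=\sum_{\mathfrak l}\nu(GZ^\circ)\le\|u\|^2 .$$
So every such sequence has a strongly convergent subsequence.

By Lemma 2 and Theorem B, $D_\infty$ has compact resolvent. Choose $c>0$ so that $[-c,c]$ contains none of its nonzero eigenvalues. Let $\mathcal E_n$ be the spectral subspace of $D_n$ for $[-c,c]$. By compactness and (∗), orthonormal eigenvectors in $\mathcal E_n$ subconverge to orthonormal vectors of $\ker D_\infty$. Hence $\dim\mathcal E_n$ is bounded, and we may assume that whole eigenbases converge.

Their limits span $\ker D_\infty$. To see this, let $u\in\ker D_\infty$ be orthogonal to them, and choose $u_n\to u$ with $u_n\perp\mathcal E_n$. Then $D_n^{-1}u_n$ is bounded in graph norm. By (∗), a limit $u'$ satisfies $D_\infty u'=u$. So $u$ lies in both the kernel and the range of $D_\infty$, and $u=0$.

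The graded characters of $\mathcal E_n$ therefore converge to that of $\ker D_\infty$. These are the characters of the indices, and they lie in a discrete set. So $\operatorname{ind}_kD_t=\operatorname{ind}_kD_\infty$ for all large $t$.

The same argument applies when $t_n$ tends to a finite allowed value. In that case $I_n$ is the identity, and compactness follows from Lemma 7 and Rellich's theorem. So the index is also locally constant in $t$. ∎

## 6. Weak coupling for $d=9$

Let $\mathcal M=\operatorname{Hom}(\mathfrak{su}(2),\mathfrak g)$.

**Proposition 9.** *For $d=9$ and small $t>0$, we have $\operatorname{ind}_0D_t=\mathbb C[\mathcal M/G]$.*

For $\mathfrak u(N)$, the mode calculation below is that of [DSV].

*Proof.* After a dilation,
$$\widetilde H_t=-t^2\Delta+t^{-2}W+2i\rho\big(Y_X-\tfrac32\Gamma\big),\qquad W=V-12\Xi+\sum m_k^2|X^k|^2 .$$
The function $W$ is the sum of the following squares:

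- the three terms $|[X^a,X^b]-2X^c|^2$, for cyclic permutations $(a,b,c)$ of $(1,8,9)$;
- the terms $|X^p|^2$, for $2\le p\le7$;
- the squares of the remaining commutators.

So its zero set is $\mathcal M$. By (12), $W\ge\frac12|X|^2$ for large $|X|$. In particular $\mathcal M$ is compact.

Fix $\varphi\in\mathcal M$, and decompose $\mathfrak g_{\mathbb C}$ into irreducible $\mathfrak{su}(2)$-modules $\mathsf V_n$ of dimension $n+1$. The Casimir operator $-\sum_a(\operatorname{ad}\varphi^a)^2$ equals $n(n+2)$ on $\mathsf V_n$. We compute the contribution of one summand to the quadratic approximation at $\varphi$.

*Bosons.* The six directions $p$ give the frequency $n+1$ with multiplicity $6(n+1)$. In the other three directions, the linearization of $[X^a,X^b]-2X^c$ acts on
$$\mathsf V_n\otimes\mathsf V_2=\mathsf V_{n+2}\oplus\mathsf V_n\oplus\mathsf V_{n-2}$$
with eigenvalues $-(n+2)$, $0$ and $n$, by the Casimir formula. The middle summand is absent for $n=0$, and the last is absent for $n\le1$. The zero modes are thus exactly the tangent vectors to $G\varphi$. So $\mathcal M$ is a finite union of orbits, each a nondegenerate minimum in the normal directions. The frequencies sum to
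$$6(n+1)^2+(n+2)(n+3)+n(n-1)=8n^2+16n+12 .$$

*Fermions.* The matrices $-\Gamma\gamma^a$, $a=1,8,9$, satisfy the same commutation relations as the $\varphi^a$. They identify the complex space $(S,\Gamma)$ with $\mathsf V_1\otimes\mathbb C^4$. Write $Y_\varphi-\frac32\Gamma=-\Gamma(\Gamma Y_\varphi+\frac32)$. The last factor equals $n+\frac32$ on $\mathsf V_{n+1}\otimes\mathbb C^4$, and $-(n+\frac12)$ on $\mathsf V_{n-1}\otimes\mathbb C^4$. The vacuum energy is therefore
$$-4(n+2)(n+\tfrac32)-4n(n+\tfrac12)=-(8n^2+16n+12).$$

Thus the normal oscillator at $\varphi$ has a unique ground state, of energy zero. Its fermionic factor spans the top exterior power of
$$\bigoplus_{n\ge1}\operatorname{Hom}_{\mathfrak{su}(2)}(\mathsf V_n,\mathfrak g_{\mathbb C})\otimes\mathsf V_{n-1}\otimes\mathbb C^4,$$
so it is even. An automorphism fixing $\varphi$ preserves a nondegenerate bilinear form on each multiplicity space, and so has determinant $\pm1$ there. Because of the factor $\mathbb C^4$, it fixes the vacuum. We may therefore choose the vacua over $\mathcal M$ equivariantly for all isometric automorphisms.

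For each orbit, multiply the vacuum by the normal Gaussian and cut off at a fixed small distance. Let $\mathcal E$ be the span of these trial states, and let $\Pi_{\mathcal E}$ be the projection onto it. The space $\mathcal E$ is even and isomorphic to $\mathbb C[\mathcal M/G]$. The connected semisimple group $\mathrm{Spin}(3)\times\mathrm{Spin}(6)$ preserves $\widetilde H_t$ and each orbit. It acts on each trial state by a character, which must be trivial. Hence $J=0$ on $\mathcal E$.

The Gaussians have width $t$, and derivatives along the orbits cost $O(t^2)$. So Taylor expansion shows that the quadratic form of $\widetilde H_t$ is $o(1)$ on $\mathcal E$.

For a lower bound, use a quadratic partition of unity to split a state into two parts: one within distance $\delta$ of $\mathcal M$, and one at distance at least $\delta/2$. The localization error is $O(t^2/\delta^2)$. On the second part the potential tends uniformly to $+\infty$. On the first part we argue fibrewise as in Lemma 5, noting that an invariant state is determined by one normal fibre for each orbit. Letting $t\to0$ and then $\delta\to0$ gives
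$$\widetilde H_t\ge c(1-\Pi_{\mathcal E})-o(1)$$
for some $c>0$.

By (11) and the min–max principle, $\Pi_{\mathcal E}$ maps the spectral subspace of $D_t^2|_{J=0}$ for $[0,c/4]$ isomorphically onto $\mathcal E$. This map is even and equivariant, so the index is $\mathcal E$. ∎

## 7. Proof of Theorem A

We need the invariance theorem of [SS2, HH], and we include a proof valid for all $\mathfrak g$.

**Lemma 10.** *If $d=5,9$, then all $J_j$ vanish on $\mathcal K(\mathfrak g)$, and $\mathcal K(\mathfrak g)$ is even. If $d=3$, then $\mathcal K(\mathfrak g)$ is purely even or purely odd.*

*Proof.* The finite-dimensional space $\mathcal K(\mathfrak g)$ is invariant under the $J_j$. Let $\Omega,\Omega'\in\mathcal K(\mathfrak g)$ and $\beta=\kappa(|X|/R)$. For every $\epsilon$,
$$|\langle\beta\Omega',\{Q,M\}\Omega\rangle|=|\langle[Q,\beta]\Omega',M\Omega\rangle|\le C\int_{|X|\ge R/2}|\Omega'||\Omega|\longrightarrow0\qquad(R\to\infty).$$
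The operators $Q^2$ and $M^2$ do not depend on $\epsilon$. Subtracting two instances of (2), we find that the restriction of $\sigma_1J_1+\sigma_2J_2+\sigma_3J_3-2\sigma_4J_4$ to $\mathcal K(\mathfrak g)$ is the same for all planes $S_\sigma\subset S$. For $d=9$ this forces all $J_j$ to vanish. It does so for $d=5$ as well, since there $J_3=J_4$.

The $d=3$ model can also be realized by $\gamma^1,\gamma^8,\gamma^9$ acting on $\{\tau_1=\tau_2=\tau_3\}$. The proof of Lemma 1 applies to this realization, with the term $\Xi$ retained. Its two planes differ only in $\sigma_4$. So the rotation generator $J_4$ vanishes on $\mathcal K(\mathfrak g)$, and $\mathrm{Spin}(3)$ acts trivially. In our original realization this gives $J_1=0$.

Finally, $e^{i\pi J_1}$ is the grading operator if $d=5,9$. If $d=3$, it is $(-1)^{\dim\mathfrak g}$ times the grading operator. ∎

For $d=5,9$, Proposition 8 and Lemmas 2, 3 and 10 give
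$$\operatorname{ind}_0D_t=\bigoplus_{\mathfrak l\in\mathcal L}\mathcal K([\mathfrak l,\mathfrak l])^{G_{\mathfrak l}}. \tag{13}$$

**The case $d=5$.** At $t=0$ the left side of (13) is $1$, by Lemma 2 applied to the Euclidean space $\mathfrak g$. The Cartan subalgebra already contributes $1$ to the right side. So $\mathcal K(\mathfrak g)=0$.

**The case $d=3$.** By induction on $\dim\mathfrak g$, only the Cartan subalgebra and $\mathfrak g$ itself can contribute to $\mathcal H_\infty$. Let $k\le0$. By Lemma 2, neither $D_0$ nor the Cartan summand of $D_\infty$ has kernel in $\{J=k\}$. Proposition 8 and Lemma 10 then give $\mathcal K(\mathfrak g)\cap\{J=k\}=0$.

The irreducible Clifford module is isomorphic to its complex conjugate. So there is an antiunitary map $\Theta$ of $\mathcal F_{\mathfrak g}$ commuting with $\theta(p)$ for all real $p$. The map $\psi(X)\mapsto\Theta\psi(-X)$ commutes with $G$ and $H$, and reverses the sign of $J$. Hence the sectors with $k>0$ vanish too, and $\mathcal K(\mathfrak g)=0$.

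**The case $d=9$.** We use the compact form of the Bala–Carter correspondence:
$$\mathcal M/G\ \cong\ \bigsqcup_{\mathfrak l\in\mathcal L}\operatorname{Dist}([\mathfrak l,\mathfrak l])/G_{\mathfrak l}. \tag{14}$$
To prove it, take $\varphi\in\mathcal M$ and choose a maximal abelian subalgebra $\mathfrak a$ of its centralizer. This choice is unique up to conjugation by the stabilizer of $\varphi$. Let $\mathfrak l$ be the centralizer of $\mathfrak a$. By maximality, the centralizer of $\varphi$ in $\mathfrak l$ is $\mathfrak a$. So $\mathfrak l$ has centre $\mathfrak a$, and $\varphi$ is distinguished in $[\mathfrak l,\mathfrak l]$. Conversely, if $\varphi$ is distinguished in $[\mathfrak l,\mathfrak l]$, then the centre of $\mathfrak l$ is maximal abelian in the centralizer of $\varphi$. This proves (14), compatibly with automorphisms.

By Proposition 9, (13) and (14), there is an isomorphism of representations of $\operatorname{Out}$,
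$$\bigoplus_{\mathfrak l\in\mathcal L}\mathcal K([\mathfrak l,\mathfrak l])^{G_{\mathfrak l}}\ \cong\ \bigoplus_{\mathfrak l\in\mathcal L}\mathbb C\big[\operatorname{Dist}([\mathfrak l,\mathfrak l])\big]^{G_{\mathfrak l}} .$$
We now use induction on $\dim\mathfrak g$, starting from $\mathfrak g=0$. For proper $\mathfrak l$, the spaces $\mathcal K([\mathfrak l,\mathfrak l])$ and $\mathbb C[\operatorname{Dist}([\mathfrak l,\mathfrak l])]$ are isomorphic as representations of the group of all isometric automorphisms of $[\mathfrak l,\mathfrak l]$. So the proper Levi subalgebras contribute isomorphic representations of $\operatorname{Out}$ to the two sides. Cancelling them leaves
$$\mathcal K(\mathfrak g)\cong\mathbb C[\operatorname{Dist}(\mathfrak g)].\qquad∎$$
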